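\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\DeclareMathOperator{\cc}{cc}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\LS}{\mathrm{LS}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\labelenumi}{(\roman{enumi})}

\title{Lift-and-project versus Gomory--Chv\'atal cuts\\ via affine reductions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
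\maketitle

\begin{abstract}
We study whether the Lov\'asz--Schrijver proof system simulates Cutting Planes. Using recursive reductions, we show that a split cut in \(n\) binary variables, with coefficients at most \(B\), can be derived up to an error \(\delta\) with \((nB/\delta)^{O(\log n)}\) lift-and-project cuts. Hence Lov\'asz--Schrijver quasi-polynomially simulates Cutting Planes refutations with polynomially bounded coefficients. The symmetric knapsack problem, proposed by Grigoriev, Hirsch and Pasechnik as a hard instance, and the Tseitin formulas have Lov\'asz--Schrijver refutations of size \(n^{O(\log n)}\). The error cannot be avoided: we show that deriving one Gomory--Chv\'atal cut exactly can take \(2^n/n^3\) cuts, even with semidefinite cuts and arbitrary real coefficients. For proofs of optimality, this answers the simulation question in the negative.
\end{abstract}

\section{Introduction}

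Two families of cutting planes are basic to 0/1 programming. Gomory--Chv\'atal cuts, and more generally split cuts, use that every integer linear form takes integer values. The lift-and-project cuts of \cite{BCC93} and the matrix cuts of \cite{LS91} use only that each variable is \(0\) or \(1\). The resulting proof systems are Cutting Planes (CP), Lov\'asz--Schrijver (\(\LS\)), and its semidefinite version \(\LS_+\). It is known that CP does not polynomially simulate \(\LS\) \cite{OP19}, while the converse question has remained open.

There was good reason to expect that \(\LS\) is far weaker on parity arguments. The equation \(2\sum_i x_i=2r+1\) is refuted by a single rounding step, but for \(r\approx n/2\) it needs \(\LS_+\) proofs of linear depth and tree-like proofs of exponential size. In this work we show that, once derived inequalities may be reused, the answer depends on precision.
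\begin{enumerate}
\item A rounding step can be imitated up to an inverse polynomial error by quasi-polynomially many lift-and-project cuts. This suffices for refutations with small coefficients, since each rounding absorbs the errors made before it.
\item Imitating a rounding step exactly requires exponentially many cuts, even in \(\LS_+\).
\end{enumerate}

Our main tool resembles the affine reductions of Braun, Pokutta and Zink \cite{BPZ14}. There, a formulation has to serve all objective functions at once. Objectives can therefore be rewritten by nonnegative combinations and shifts, with a controlled loss in the guarantee. We impose the same uniformity on derivations and allow the shift to be an affine function. This lets us reduce a rounding step to polynomially many rounding steps in half as many variables.

\subsection*{Related work}

Jeroslow \cite{Jer74} showed that the equation above is exponentially hard for branch-and-bound. Grigoriev, Hirsch and Pasechnik \cite{GHP02} proved exponential lower bounds for this \emph{symmetric knapsack problem} in static and tree-like \(\LS_+\), building on \cite{Gri01a}. They asked for its complexity in unrestricted \(\LS\) and proposed it as a candidate for a lower bound. They also simulated CP with polynomially bounded coefficients in \(\LS^3\), a stronger system that keeps nonlinear inequalities as lemmas. In \(\LS\) every lemma is linear.

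Tseitin formulas are exponentially hard for tree-like \(\LS_+\) \cite{KI06,PS12}, and tree-like \(\LS_+\) does not simulate tree-like CP \cite{PS12}. For the rank of the Lov\'asz--Schrijver operators see \cite{ST99,CD01,GT01}. Exponential lower bounds for proofs with reuse were obtained by Dash \cite{Das05} for lift-and-project cuts, and recently by Sheshadri \cite{She26} for \(\LS_+\) refutations. By Theorem~\ref{thm:simulation}, instances with such refutation lower bounds are also hard for CP with small coefficients.

Recursive halving of a parity argument was used for Stabbing Planes in \cite{BFI18}. It was carried over to CP by Dadush and Tiwari \cite{DT20}, and extended in \cite{FGI21}. These translations rely on exact rounding of general linear forms, which is the operation we have to build. Cuts from variable disjunctions are known to simulate branching on binary variables \cite{Das05,BCDJ23}, and for general integer variables they converge to the integer hull in the limit \cite{OM01}. Lemma~\ref{lem:sweep} can be viewed as a quantitative relative of these facts. Our lower bound combines bottleneck counting \cite{Hak85} with a two-point variant of the knapsack pseudo-expectation of \cite{Gri01a}.

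\subsection*{Contribution}

All results are unconditional. The upper bounds use only lift-and-project cuts, and the lower bound holds for \(\LS_+\).

\begin{enumerate}
\item \textbf{Reduction mechanism.} We define affine reductions for derivations. We use them to simulate branching on the \emph{real} value of an affine function, at polynomial cost and with a constant factor loss in the guarantee (Lemma~\ref{lem:sweep}).

\item \textbf{Simulation of rounding.} We approximate arbitrary split cuts (Theorem~\ref{thm:split}). A CP refutation of length \(s\) with integers bounded by \(B\) then becomes an \(\LS\) refutation of length \(s(nB)^{O(\log n)}\) (Theorem~\ref{thm:simulation}). We also obtain short refutations of the symmetric knapsack problem and of inconsistent parity equations, for which we know of no earlier subexponential bound in \(\LS\).

\item \textbf{Hardness of exact rounding.} We prove that \(\LS_+\) needs \(2^n/n^3\) cuts to solve Jeroslow's maximization problem (Theorem~\ref{thm:lower}). This is optimal up to the factor \(n^3\).
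\end{enumerate}

The table gives the number of cuts for \(n=2r\) variables. The last two rows start from \(2\sum_i x_i\le 2r+1\).

\begin{center}
\begin{tabular}{l|c|c|c}
Task & CP & tree-like \(\LS_+\) & with reuse (new)\\ \hline\hline
refute \(2\sum_i x_i=2r+1\) & \(1\) & \(2^{\Omega(n)}\) & \(n^{O(\log n)}\) in \(\LS\)\\
refute Tseitin on expanders & \(n^{O(\log n)}\) & \(2^{\Omega(n)}\) & \(n^{O(\log n)}\) in \(\LS\)\\
derive \(\sum_i x_i\le r+1/n\) & \(1\) & --- & \(n^{O(\log n)}\) in \(\LS\)\\
derive \(\sum_i x_i\le r\) & \(1\) & --- & at least \(2^n/n^3\) in \(\LS_+\)
\end{tabular}
\end{center}

The negative answer concerns derivations of inequalities. For refutations our simulation is quasi-polynomial and needs small coefficients. We do not determine whether either restriction can be removed.

\section{Cutting-plane proofs}

Throughout, \(n\ge2\). A \emph{line} is an affine function \(\ell\) on \(\R^n\), read as the inequality \(\ell\ge0\). The \emph{literals} are the functions \(x_i\) and \(1-x_i\). A \emph{system} \(\A\) is a finite set of lines, always understood to contain the literals and the constant \(1\).

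\begin{definition}[Derivations]
A \emph{derivation} from \(\A\) is a sequence of lines called \emph{cuts}, each justified by one of the rules below. At any stage, a line is \emph{available} if it is a nonnegative combination of \(\A\) and the cuts made so far. The derivation \emph{derives} the lines that are available at its end, and it is a \emph{refutation} if it derives \(-1\). Its \emph{length} is the number of cuts.
\end{definition}

Every affine function that is nonnegative on \([0,1]^n\) is available from the start. We use this fact without further mention.

\begin{definition}[Cuts]\label{def:cuts}
A line \(\ell\) is
\begin{enumerate}
\item a \emph{split cut} if \(\ell+\alpha S\) and \(\ell+\beta(1-S)\) are available for some \(\alpha,\beta\ge0\) and some affine function \(S\) with integer coefficients, including the constant term;
\item a \emph{lift-and-project cut} if this holds with \(S=x_i\) for some \(i\);
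\item an \emph{\(\LS_+\) cut} if
\begin{equation}\label{eq:ls}
\ell=\sum_{u\text{ literal}}u\,p_u+\sum_i\beta_i(x_i^2-x_i)+\sum_j q_j^2
\end{equation}
with available lines \(p_u\), real numbers \(\beta_i\) and affine functions \(q_j\). It is an \emph{\(\LS\) cut} if no squares \(q_j^2\) are used.
\end{enumerate}
\end{definition}

Lift-and-project cuts are \(\LS\) cuts, because
\[
\ell=(1-x_i)(\ell+\alpha x_i)+x_i\bigl(\ell+\beta(1-x_i)\bigr)+(\alpha+\beta)(x_i^2-x_i).
\]
Lines of \(\A\) have \emph{depth} \(0\). The depth of a cut is one more than the largest depth of a line used to form its available premises.

\begin{definition}[Cutting Planes]
A \emph{CP refutation} of an integer system \(\A\) is a sequence of integer inequalities \(a\cdot x\ge b\), ending in \(0\ge b\) with \(b\ge1\). Each inequality belongs to \(\A\) or is obtained from two earlier ones, \(a_1\cdot x\ge b_1\) and \(a_2\cdot x\ge b_2\), via
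\[
a=\frac{c_1a_1+c_2a_2}{c},\qquad b=\left\lceil\frac{c_1b_1+c_2b_2}{c}\right\rceil
\]
with integers \(c_1,c_2\ge0\) and \(c\ge1\). The refutation is \emph{\(B\)-bounded} if all these integers have absolute value at most \(B\).
\end{definition}

\section{Affine reductions for derivations}

Fix a system \(\A\). For a finite set \(G\) of affine functions, we want to certify that \(\max_{g\in G}g\ge\varepsilon\) on the 0/1 solutions of \(\A\). The maximum is not affine, so we ask for the same bound on every affine function that is known to dominate \(G\).

\begin{definition}[Cut complexity]
The \emph{cut complexity} \(\cc(G,\varepsilon)\) is the least \(T\) with the following property. For every affine function \(y\), the line \(y-\varepsilon\) can be derived from \(\A\cup\{y-g\mid g\in G\}\) with at most \(T\) lift-and-project cuts.
\end{definition}

\begin{definition}[Reductions]
Let \(G\) and \(H\) be finite sets of affine functions. A \emph{reduction} from \(G\) to \(H\) is a pair \((\lambda,\mu)\), where \(\lambda>0\) and \(\mu\) is an affine function, the \emph{shift}. We require that for every \(h\in H\) some \(g\in\conv G\) satisfies \(g\ge\lambda h+\mu\) on \([0,1]^n\).
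\end{definition}

\begin{proposition}[Reductions of derivations]\label{prop:reduction}
Let \((\lambda,\mu)\) be a reduction from \(G\) to \(H\). If \(y-g\) is available for all \(g\in G\), then \(y-\mu-\lambda\eta\) can be derived with \(\cc(H,\eta)\) further lift-and-project cuts. In particular, if \(\mu=0\) then \(\cc(G,\lambda\eta)\le\cc(H,\eta)\).
\end{proposition}

\begin{proof}
Put \(y'=(y-\mu)/\lambda\). For \(h\in H\) and the corresponding \(g\in\conv G\), the line
\[
\lambda(y'-h)=(y-g)+(g-\lambda h-\mu)
\]
is available. Apply the definition of \(\cc(H,\eta)\) to \(y'\).
\end{proof}

We now come to the main step. Suppose that we can certify a bound for \(G\) whenever the value of an affine function \(S\) is prescribed. We would like to branch on this value, but a set of lines cannot express a case distinction. Instead, we bound \(y\) from below by the tangents of a flat parabola in \(S\). Two tangents meet in a corner, and a corner acts as a penalty for leaving one particular value of \(S\). So each corner can be cut off by a reduction. Doing this at all corners raises the whole parabola.

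\begin{lemma}[Branching on a real value]\label{lem:sweep}
Let \(W,N\) be positive integers and \(\varepsilon=1/N\). Let \(S\) be affine with \(|S|\le W\) on \([0,1]^n\), and let \(0\in\conv G\). If
\[
\cc\bigl(G\cup\{\pm(S-\theta)\},\varepsilon\bigr)\le T\qquad\text{for all }\theta\in\R,
\]
then \(\cc(G,\varepsilon/4)\le40(WN)^3\,T\).
\end{lemma}

\begin{proof}
Let \(y-g\) be available for all \(g\in G\). Then \(y\) is available too. Set
\[
\omega=\frac\varepsilon2,\qquad \kappa=\frac{\varepsilon}{4W^2},\qquad \sigma=2\kappa\omega\le\frac14,\qquad \Theta=\omega\Z\cap[-W,W].
\]
Consider the affine functions
\[
L_{\theta,\tau}=\tau+\kappa(2\theta S-\theta^2).
\]
They satisfy \(L_{\theta,\tau}\le\tau+\kappa S^2\) and
\begin{equation}\label{eq:tangents}
L_{\theta\pm\omega,\tau}=L_{\theta,\tau}-\kappa\omega^2\pm\sigma(S-\theta).
\end{equation}
We say that \emph{level \(\tau\) is reached} if \(y-L_{\theta,\tau}\) is available for all \(\theta\in\Theta\). Level \(-\varepsilon/4\) is reached at the start, since \(\kappa S^2\le\varepsilon/4\) on the cube.

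Suppose that a level \(\tau\le\varepsilon/4\) is reached. By \eqref{eq:tangents} and \(|S|\le W\), on the cube we have
\[
L_{W+\omega,\tau}\le L_{W,\tau}\qquad\text{and}\qquad L_{-W-\omega,\tau}\le L_{-W,\tau}.
\]
Hence both lines \(y-L_{\theta\pm\omega,\tau}\) are available for every \(\theta\in\Theta\), including the endpoints.

Fix \(\theta\in\Theta\) and let \(G^+=G\cup\{L_{\theta-\omega,\tau},L_{\theta+\omega,\tau}\}\). Write
\[
P=L_{\theta,\tau}-\kappa\omega^2=v+2\kappa\theta(S-\theta),\qquad v=\tau+\kappa\theta^2-\kappa\omega^2\le\varepsilon/2.
\]
We claim that \((\sigma,\,P-\sigma\varepsilon/2)\) is a reduction from \(G^+\) to \(G\cup\{\pm(S-\theta)\}\).

By \eqref{eq:tangents}, \(\conv G^+\) contains \(P+\rho(S-\theta)\) whenever \(|\rho|\le\sigma\). The choices \(\rho=\pm\sigma\) give the required inequality for \(h=\pm(S-\theta)\). For \(h\in G\), take \(\rho=2\sigma\kappa\theta/(1-\sigma)\). As \(|2\kappa\theta|\le1/2\le1-\sigma\), we have \(|\rho|\le\sigma\). Thus \(\conv G^+\) contains
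\[
\sigma h+(1-\sigma)\bigl(P+\rho(S-\theta)\bigr)=P+\sigma(h-v)\ge\sigma h+P-\sigma\varepsilon/2.
\]
This proves the claim.

By Proposition~\ref{prop:reduction}, at most \(T\) cuts derive \(y-P-\sigma\varepsilon/2\). Since \(\sigma\varepsilon/2=2\kappa\omega^2\), this line equals \(y-L_{\theta,\tau+\kappa\omega^2}\). Doing so for all \(\theta\in\Theta\) reaches level \(\tau+\kappa\omega^2\), at a cost of \(|\Theta|T\le5WN\,T\) cuts.

After \((\varepsilon/2)/(\kappa\omega^2)=8W^2N^2\) such rounds we reach level \(\varepsilon/4\). The line for \(\theta=0\) is then \(y-\varepsilon/4\).
\end{proof}

Each line of one round is used by both of its neighbors in the next round. This reuse is what avoids the tree-like lower bounds.

\section{Simulation of rounding}

We first certify integrality for functions of few variables, and then for their sums.

\begin{definition}[Locally integral functions]
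An affine function \(f\) is \emph{\(w\)-locally integral} if there is a set \(I\) of at most \(w\) variables such that
\begin{enumerate}
\item \(f\) depends only on \(I\), and
\item for every \(p\in\{0,1\}^I\), either \(f(p)\in\Z\) or some line of \(\A\) depending only on \(I\) is negative at \(p\).
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:local}
If \(f\) is \(w\)-locally integral and \(\dist(\theta,\Z)\ge\varepsilon>0\), then \(\cc(\{\pm(f-\theta)\},\varepsilon)\le2^w\).
\end{lemma}

\begin{proof}
Let \(y\pm(f-\theta)\) be available, so that \(y\) is available too. For every \(p\in\{0,1\}^I\) there is an affine function \(g_p\) of the variables in \(I\) such that \(y-g_p\) is available and \(g_p(p)\ge\varepsilon\). Indeed, if \(f(p)\in\Z\), one of \(\pm(f-\theta)\) will do. Otherwise take a negative multiple of a line that is negative at \(p\).

For a partial assignment \(p\), let \(d_p\) be the sum of the literals that \(p\) makes false. Let \(M\) bound the absolute values of the coefficients of all \(g_p\). For \(p\in\{0,1\}^I\) we have \(g_p-\varepsilon+Md_p\ge0\) on the cube, so \(y-\varepsilon+Md_p\) is available.

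If \(p\) leaves \(x_i\) unassigned, then \(y-\varepsilon+Md_p\) is a lift-and-project cut from the lines for its two extensions to \(x_i\). Eliminating the variables of \(I\) in turn derives \(y-\varepsilon\) with fewer than \(2^w\) cuts.
\end{proof}

\begin{proposition}[Integrality of sums]\label{prop:sums}
Let \(F\) be a sum of at most \(2^k\) functions \(f_j\), each \(w\)-locally integral. Let \(W,N\) be positive integers with \(\sum_j\max_{[0,1]^n}|f_j|\le W\). If \(\dist(\theta,\Z)\ge1/N\), then
\[
\cc\left(\{\pm(F-\theta)\},\frac1{16^kN}\right)\le2^w\bigl(40(16^kWN)^3\bigr)^k.
\]
\end{proposition}

\begin{proof}
We use induction on \(k\). The case \(k=0\) is Lemma~\ref{lem:local}. For \(k\ge1\), write \(F=F_1+F_2\), where each part has at most \(2^{k-1}\) terms. Let \(G=\{\pm(F-\theta)\}\).

Let \(\theta_1\in\R\) be arbitrary and put \(\theta_2=\theta-\theta_1\). For some \(i\in\{1,2\}\) we have \(\dist(\theta_i,\Z)\ge1/(2N)\). The convex hull of \(G'=G\cup\{\pm(F_1-\theta_1)\}\) contains both \(\pm(F_1-\theta_1)/2\) and \(\pm(F_2-\theta_2)/2\). So \((1/2,0)\) is a reduction from \(G'\) to \(\{\pm(F_i-\theta_i)\}\).

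Proposition~\ref{prop:reduction} and the induction hypothesis, applied with \(2N\), give
\[
\cc\left(G',\frac1{4\cdot16^{k-1}N}\right)\le2^w\bigl(40(2\cdot16^{k-1}WN)^3\bigr)^{k-1}.
\]
Now apply Lemma~\ref{lem:sweep} with \(S=F_1\).
\end{proof}

The proposition yields a small fraction of a split cut. One more use of branching, repeated many times, yields almost all of it. In Definition~\ref{def:cuts} we may assume \(\alpha,\beta\le1\) after scaling the cut.

\begin{theorem}[Approximation of split cuts]\label{thm:split}
Let \(W,N\) be positive integers. Let \(S\) be an affine function with integer coefficients whose absolute values, including the constant term, sum to at most \(W\). Let \(\alpha,\beta\in[0,1]\). If \(\ell+\alpha S\) and \(\ell+\beta(1-S)\) are available, then \(\ell+1/N\) can be derived with \((nWN)^{O(\log n)}\) lift-and-project cuts.
\end{theorem}

\begin{proof}
We may assume \(\alpha+\beta>0\). A convex combination of the two premises is \(\ell+\alpha\beta/(\alpha+\beta)\), so \(\ell+1\) is available. Set
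\[
\delta=\frac1N,\qquad k=\lceil\log_2(n+1)\rceil,\qquad \varepsilon=\frac1{2\cdot16^kN}\le\frac\delta4.
\]
Suppose that \(y=\ell+\gamma\) is available for some \(\gamma\ge\delta\). Then \(y-g\) is available for every \(g\) in
\[
G=\{0,\ \gamma-\alpha S,\ \gamma-\beta(1-S)\}.
\]
We bound the cut complexity of \(G_\theta=G\cup\{\pm(S-\theta)\}\) in three cases.
\begin{enumerate}
\item If \(\theta\le\delta/2\), then \(\conv G_\theta\) contains the constant \((\gamma-\alpha\theta)/(1+\alpha)\ge\delta/4\). Hence \(\cc(G_\theta,\varepsilon)=0\).
\item If \(\theta\ge1-\delta/2\), the same holds with the constant \((\gamma-\beta(1-\theta))/(1+\beta)\).
\item Otherwise \(\dist(\theta,\Z)\ge1/(2N)\). The function \(S\) is a sum of \(n+1\) functions that are \(1\)-locally integral. Proposition~\ref{prop:sums} gives \(\cc(G_\theta,\varepsilon)\le(nWN)^{O(\log n)}\).
\end{enumerate}
By Lemma~\ref{lem:sweep} we can derive \(\ell+\gamma-\varepsilon/4\) with \((nWN)^{O(\log n)}\) cuts. At most \(4/\varepsilon\) repetitions bring \(\gamma\) from \(1\) down to at most \(\delta\).
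\end{proof}

\begin{corollary}[Approximate rounding]\label{cor:round}
Let \(S\) and \(W\) be as above, and let \(\delta=1/N\) with \(N\ge2\). If \(S-\delta\) is available, then \(S-1+\delta\) can be derived with \((nWN)^{O(\log n)}\) lift-and-project cuts.
\end{corollary}

\begin{proof}
Take \(\ell=\delta(S-1)\), \(\alpha=1-\delta\) and \(\beta=\delta\). Then \(\ell+\alpha S=S-\delta\) and \(\ell+\beta(1-S)=0\). Theorem~\ref{thm:split}, applied with \(N^2\), derives \(\ell+\delta^2=\delta(S-1+\delta)\).
\end{proof}

\begin{remark}[Encoding length]\label{rem:bits}
For rational data, these bounds on the length also bound the size in bits, up to a polynomial in the length and the input size. Each level of the recursion rescales \(y\) and adds a combination of \(1\) and a partial sum of the \(f_j\). The scalars involved have \(O(k+\log(WN))\) bits, and there are \(O(k)\) levels. So all cuts and their premises have polynomial encoding length. By Carath\'eodory's theorem and Cramer's rule, each premise is a combination of at most \(n+1\) earlier lines with multipliers of polynomial encoding length.
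\end{remark}

\subsection{Cutting Planes refutations}

\begin{theorem}[Simulation]\label{thm:simulation}
If \(\A\) has a \(B\)-bounded CP refutation with \(s\) inequalities, then it has a refutation with \(s(nB)^{O(\log n)}\) lift-and-project cuts. In particular, \(\LS\) quasi-polynomially simulates CP refutations with polynomially bounded coefficients.
\end{theorem}

\begin{proof}
Let \(\delta=1/(4B)\). For each inequality \(a\cdot x\ge b\) of the CP refutation in turn, we derive \(a\cdot x-b+\delta\). For inequalities of \(\A\) this line is already available.

For an inference, combining the lines of its two premises gives
\[
a\cdot x\ \ge\ \frac{c_1b_1+c_2b_2}{c}-\frac{(c_1+c_2)\delta}{c}\ \ge\ b-1+\frac1c-\frac1{2c}\ \ge\ b-1+\delta.
\]
Corollary~\ref{cor:round} with \(S=a\cdot x-b+1\) derives \(a\cdot x-b+\delta\). The last line obtained in this way is a negative constant. The bound on the size follows from Remark~\ref{rem:bits}.
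\end{proof}

\subsection{Examples}

\begin{corollary}[Symmetric knapsack]
If \(\dist(\theta,\Z)\ge1/N\), then the equation \(\sum_ix_i=\theta\) has a refutation with \((nN)^{O(\log n)}\) lift-and-project cuts.
\end{corollary}

\begin{proof}
Apply Proposition~\ref{prop:sums} to \(F=\sum_ix_i\) and \(y=0\).
\end{proof}

We encode a parity equation by its clauses. In the notation of Lemma~\ref{lem:local}, these are the lines \(d_p-1\) for the assignments \(p\) to its variables that violate it.

\begin{corollary}[Parity equations]\label{cor:tseitin}
Every inconsistent system of linear equations modulo \(2\) in \(n\) variables, with at most \(w\) variables per equation, has a refutation with \(2^wn^{O(\log n)}\) lift-and-project cuts. This includes the Tseitin formulas of graphs with \(n\) edges and maximum degree \(w\).
\end{corollary}

\begin{proof}
Choose at most \(n+1\) equations \(\sum_{i\in I_j}x_i\equiv b_j\), with \(b_j\in\{0,1\}\), that add up to \(0\equiv1\). Variable \(x_i\) occurs in an even number \(2m_i\) of them, and \(\sum_jb_j\) is odd. The functions
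\[
\frac12\Bigl(\sum_{i\in I_j}x_i-b_j\Bigr)\qquad\text{and}\qquad -m_ix_i
\]
are \(w\)-locally integral. Their sum \(F\) is the constant \(\theta=-\frac12\sum_jb_j\), which has distance \(1/2\) from \(\Z\). The lines \(\pm(F-\theta)\) are zero and hence available. Proposition~\ref{prop:sums} with \(y=0\), \(N=2\) and \(W=O(n^2)\) derives a negative constant.
\end{proof}

Sum-of-squares refutations of Tseitin formulas on suitable constant-degree expanders need \(2^{\Omega(n)}\) monomials \cite{Gri01b,AH19}. Hence sum-of-squares does not polynomially simulate \(\LS\).

\section{Hardness of exact rounding}

Let \(n=2r\ge4\), and let \(\mathcal J\) be the system given by \(2\sum_ix_i\le2r+1\). One Gomory--Chv\'atal cut derives \(\sum_ix_i\le r\). By Corollary~\ref{cor:round}, \((nN)^{O(\log n)}\) lift-and-project cuts derive \(\sum_ix_i\le r+1/N\). We show that a polynomial dependence on \(N\) cannot be avoided.

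\begin{theorem}\label{thm:lower}
Let \(\delta\ge0\) and \(D\ge1\). Suppose that \(\sum_ix_i\le r+\delta\) has an \(\LS_+\) derivation from \(\mathcal J\) with fewer than \(2^n/n^3\) cuts, each of depth at most \(D\). Then
\[
\delta\ge\frac1{80D+1}.
\]
In particular, every \(\LS_+\) derivation of \(\sum_ix_i\le r\) has at least \(2^n/n^3\) cuts.
\end{theorem}

Write \(e=\sum_ix_i-r\), and let \(\Omega\) be the set of 0/1 points with \(e=0\). All lines of a derivation are valid on the integer hull \(\{x\in[0,1]^n\mid e\le0\}\). By Farkas's lemma we can fix, for each line \(\ell\), a representation
\begin{equation}\label{eq:rep}
\ell=f-\lambda e,\qquad f=\gamma+\sum_{u\text{ literal}}c_uu,\qquad \lambda,\gamma,c_u\ge0.
\end{equation}
For the literals and the constant \(1\) we take \(\lambda=0\). For the remaining line of \(\mathcal J\) we take \(f=1\) and \(\lambda=2\).

We call \(\ell\) \emph{\(t\)-safe at} \(x\in\Omega\) if \(f(x)\ge\lambda t\). Informally, \(\ell\) still permits an excess of \(t\) near \(x\). The next lemma shows that a cut cannot lower this excess much at two distant points simultaneously.

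\begin{lemma}\label{lem:twopoint}
Let \(0<t\le1/40\), and let \(x,x'\in\Omega\) differ in at least four coordinates. Let \(\ell\) be an \(\LS_+\) cut formed from lines that are \(t\)-safe at both points. Then \(\ell\) is \((t-19t^2)\)-safe at \(x\) or at \(x'\).
\end{lemma}

\begin{proof}
Substitute the common values for the coordinates on which \(x\) and \(x'\) agree. Let \(I\) be the set of remaining coordinates, so that \(|I|=2m\) with \(m\ge2\). The \(4m\) literals on \(I\) are called \emph{free}. The representations \eqref{eq:rep} keep their form. So does \eqref{eq:ls}, since a multiplier equal to \(1\) is a sum of two free literals.

Use the variables \(z_i=2x_i-1\) for \(i\in I\), so that \(e=\frac12\sum_{i\in I}z_i\). The two points become \(\pm\zeta\) for a sign vector \(\zeta\) with coordinate sum zero. Let \(\E\) denote the average over these two points.

\emph{A perturbation of \(\E\).} Set
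\[
t'=t-17t^2>0,\qquad b=\frac{t'}{m},\qquad \rho=\frac{1-2t'/3}{2m-1}\in[0,1/3].
\]
With \(J\) the all-ones matrix, define
\[
M=(1-3b)\,\zeta\zeta^{\mathsf T}+3b\bigl((1+\rho)\,\mathrm{Id}-\rho J\bigr).
\]
Let \(\pE\) be the linear functional on polynomials of degree at most two with \(\pE1=1\), \(\pE z_i=b\) and \(\pE z_iz_j=M_{ij}\). It has the following properties, where \(u,v\) are free literals and \(q\) is affine.
\begin{enumerate}
\item \(\pE(x_i^2-x_i)=0\), because \(M_{ii}=1\).
\item \(\pE[(e-t')q]=0\). Indeed, \(\pE e=mb=t'\), and each row of \(M\) sums to \(2bt'=2mb^2\).
\item \(\pE q^2\ge0\). The matrix \(M-b^2J\) annihilates the all-ones vector. On the orthogonal complement it acts as \((1-3b)\zeta\zeta^{\mathsf T}+3b(1+\rho)\mathrm{Id}\), so it is positive semidefinite.
\item \(\pE u\ge(1-b)/2\ge3/8\) and \(\pE uv\ge0\). For literals of the same variable, the second claim follows from (i). For \(i\ne j\) we have \(|M_{ij}|\le1-2b\), and therefore \(4\,\pE uv\ge1-2b-|M_{ij}|\ge0\).
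\item \(|\pE u-\E u|\le b/2\) and \(|\pE uv-\E uv|\le3b/2\), because \(|M_{ij}-\zeta_i\zeta_j|\le4b\).
\end{enumerate}

\emph{The premises.} Let \(f-\lambda e\) be a line used by the cut, and let \(u\) be a free literal. We claim that \(\pE[u(f-\lambda e)]\ge0\). For \(\lambda=0\) this follows from (iv). Otherwise scale the line so that \(\lambda=1\).

Let \(\bar f\) be obtained from \(f\) by replacing each of \(\gamma\) and \(c_v\) by its minimum with \(t\). Since \(f\ge t\) at the two 0/1 points, also \(\bar f\ge t\) there. Hence \(\E[u(\bar f-t)]\ge0\). The constant term of \(\bar f-t\) and its \(4m\) literal coefficients have absolute value at most \(t\). Thus (v) gives
\[
\pE[u(\bar f-t)]\ge-t\left(\frac b2+4m\cdot\frac{3b}2\right)\ge-\frac{25}4t^2.
\]
By (iv) we have \(\pE[u(f-\bar f)]\ge0\), and by (ii) and (iv),
\[
\pE[u(t-e)]=(t-t')\,\pE u\ge\frac{51}8t^2.
\]
Adding these three estimates proves the claim.

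\emph{The cut.} Applying \(\pE\) to \eqref{eq:ls} and using (i), (iii) and the claim, we get \(\pE\ell\ge0\). Write \(\ell=f-\lambda e\). If \(\lambda=0\), there is nothing to prove, so scale to \(\lambda=1\). Then \(\pE f\ge t'\).

We may assume that \(f<t\) at both points. Every free literal is true at one of them, so all \(c_v\) are smaller than \(t\). By (v),
\[
\E f\ge\pE f-4m\cdot t\cdot\frac b2\ge t'-2t^2=t-19t^2.
\]
So \(f\ge t-19t^2\) at one of the two points.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let \(\Delta=1/(40D)\) and \(t_d=\Delta-20d\Delta^2\) for \(0\le d\le D\). Then \(t_D=1/(80D)\) and \(t_{d-1}-19t_{d-1}^2\ge t_d\).

Call \(x\in\Omega\) \emph{bad} if some line of the derivation, of depth \(d\) say, is not \(t_d\)-safe at \(x\). Charge \(x\) to the first such line. The lines of \(\mathcal J\) are \(t_0\)-safe everywhere, so only cuts are charged.

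Suppose that \(x\) and \(x'\) are charged to the same cut, of depth \(d\). All lines used by this cut come earlier and have smaller depth, so they are \(t_{d-1}\)-safe at both points. By Lemma~\ref{lem:twopoint}, the points differ in at most two coordinates. Hence each cut is charged at most \(r^2+1\) times. Since
\[
\frac{|\Omega|}{r^2+1}\ge\frac{2^n}{(n+1)(r^2+1)}\ge\frac{2^n}{n^3},
\]
some point \(x\in\Omega\) is not bad. All lines are \(t_D\)-safe at \(x\).

The derived line is a nonnegative combination
\[
\delta-e=\sum_jw_j(f_j-\lambda_je).
\]
With \(\Lambda=\sum_jw_j\lambda_j\), this reads \(\sum_jw_jf_j=\delta+(\Lambda-1)e\). The left side is nonnegative at the all-ones vector, so \(\Lambda\ge1-\delta/r\ge1-\delta\). Evaluating at \(x\) gives
\[
\delta\ge\Lambda t_D\ge\frac{1-\delta}{80D},
\]
which is the claimed bound.
\end{proof}

The elimination argument of Lemma~\ref{lem:local}, applied to all \(n\) variables, derives \(\sum_ix_i\le r\) with fewer than \(2^n\) lift-and-project cuts. So the last statement of Theorem~\ref{thm:lower} is tight up to the factor \(n^3\).

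\section{Final Remarks}

\begin{enumerate}
\item The two bounds give a trade-off between length and depth. Take \(\delta=n^{-\lceil\log_2 n\rceil}\). Then \(\sum_ix_i\le r+\delta\) has a derivation of depth \(n\), and another of quasi-polynomial length. Yet every \(\LS_+\) derivation with fewer than \(2^n/n^3\) cuts has depth \(n^{\Omega(\log n)}\).
\item We do not know whether the symmetric knapsack problem has \(\LS\) refutations of polynomial size. The factor \(\log n\) in our exponent is the depth of the recursion in Proposition~\ref{prop:sums}.
\item Theorem~\ref{thm:lower} uses that every line is valid on \(\Omega\), so it does not apply to refutations. A natural candidate for separating \(\LS_+\) from CP refutations with large coefficients is the equation \(\sum_ix_i=r+2^{-n}\).
\end{enumerate}

\end{document}
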